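# Quasilinear wave equations are well-posed at the scaling-critical regularity in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions $n\ge17$, every system $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=q(u)(\partial u,\partial u)$ is locally well-posed in $H^\sigma$ for all $\sigma>n/2$, and in the critical space $B^{n/2}_{2,1}$. Solutions are global if the data are small in the scale-invariant norm $\dot B^{n/2}_{2,1}$. No symmetry, null condition or weighted decay is assumed. The range $\sigma>n/2$ is sharp.

## 1. Introduction

We study, for $u:\mathbb R^{1+n}\to\mathbb R^N$,
$$\partial_t^2u=2g^{0j}(u)\partial_t\partial_ju+g^{jk}(u)\partial_j\partial_ku+q(u)(\partial u,\partial u).\tag{1}$$
Here $\partial=(\partial_t,\nabla)$, the coefficients $g$ are smooth and scalar, and $q(U)$ is any symmetric bilinear map depending smoothly on $U$. We assume hyperbolicity: the form $|\xi|_U^2=g^{jk}(U)\xi_j\xi_k+(g^{0j}(U)\xi_j)^2$ is positive definite. Write $u[t]=(u,\partial_tu)(t)$. The scaling exponent for data in $H^\sigma\times H^{\sigma-1}$ is $\sigma=n/2$.

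### Previous results

Local well-posedness for $\sigma>n/2+1$ is classical [HKM]. Following Bahouri–Chemin [BC], Tataru [T1] reached $\sigma>n/2+2/3$ for $n\ge3$, and Klainerman–Rodnianski [KR] improved this for $n=3$. The best general result is that of Smith–Tataru [ST]: $\sigma>n/2+1/2$, proved for $n=3,4,5$. It is sharp for $n=3$ [L]. Improving it for $n\ge4$ was posed as an open problem in Tataru's ICM address [T2].

Lower exponents have required additional structure.

- Ai–Ifrim–Tataru [AIT] came within $1/4$ derivative of scaling for time-like minimal surfaces, using a null condition.
- C. Wang [W] proved local well-posedness for all $\sigma>n/2$, and small-data global existence when $n\ge4$, for *spherically symmetric* solutions.
- Sterbenz [St] proved small-data global well-posedness in the critical Besov space for *semilinear* quadratic equations when $n\ge6$.

### New results

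For $f=(f_0,f_1)$ and dyadic $\nu$, let
$$|f|_\nu=\nu^{n/2}\big(\|P_\nu f_0\|_2+\nu^{-1}\|P_\nu f_1\|_2\big),\qquad \|f\|_{\mathcal B}=\sum_\nu|f|_\nu,\qquad\|f\|_{\mathcal B^-}=\sum_\nu\nu^{-1}|f|_\nu .$$
Thus $\mathcal B=\dot B^{n/2}_{2,1}\times\dot B^{n/2-1}_{2,1}$ is scale invariant. Let $\mathcal X$ be either $B^{n/2}_{2,1}\times B^{n/2-1}_{2,1}$, or $H^\sigma\times H^{\sigma-1}$ with $n/2<\sigma\le n/2+2$. Larger $\sigma$ are then covered by the classical theory. Data and solutions are called *smooth* if they take values in $H^\infty\times H^\infty$.

**Theorem 1.** *Let $n\ge17$. There is $\epsilon_0>0$ such that smooth data with $\|f\|_{\mathcal B}<\epsilon_0$ give global smooth solutions of (1). Any two such solutions satisfy*
$$\sup_t\|u[t]\|_{\mathcal B}\lesssim\|u[0]\|_{\mathcal B},\qquad \sup_t\|u[t]-u'[t]\|_{\mathcal B^-}\lesssim\|u[0]-u'[0]\|_{\mathcal B^-}.$$
*For every $T$, the solution map extends uniquely to a continuous map $\{f\in\mathcal X:\|f\|_{\mathcal B}<\epsilon_0\}\to C([-T,T];\mathcal X)$, whose values solve (1).*

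**Theorem 2.** *Let $n\ge17$ and $f\in\mathcal X$. There are $T>0$ and a neighborhood of $f$ in which smooth data give smooth solutions on $[-T,T]$. The solution map extends continuously to this neighborhood, with values in $C([-T,T];\mathcal X)$. In the Sobolev case, $T$ depends only on $\|f\|_{\mathcal X}$.*

As in [AIT], rough solutions are unique as limits of smooth solutions. Theorem 1 applies to the reduced Einstein equations in wave coordinates. After differentiation it also applies to $g^{\alpha\beta}(\partial\phi)\partial_\alpha\partial_\beta\phi=0$.

**Sharpness.** Theorem 2 fails for $\sigma\le n/2$, by Nirenberg's example $\partial_t^2u-\Delta u=(\partial_tu)^2-|\nabla u|^2$. For data $(0,f_1)$ one has $e^{-u}=1-|D|^{-1}\sin(t|D|)f_1$. For each $t>0$, the value of the last term at $x=0$ is an unbounded functional on $H^{n/2-1}$. Hence arbitrarily small smooth data blow up arbitrarily fast.

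Some restriction on the dimension is necessary [L, LW]. The value 17 comes from the method, and I do not claim that it is optimal.

### Method

The proof uses no Strichartz estimates and no parametrix. Quadratic interactions are resonant only for parallel waves. In high dimensions the resulting small divisor remains integrable after many differentiations. We use this to remove the quadratic terms, at the price of a potential $\omega^2$, where $\omega$ is a weight built from the solution. Low-frequency interactions are removed by an ordered product of diffeomorphisms of frequency space. An interaction Morawetz estimate then gives local energy decay with weight $\omega$. This weight replaces the fixed radial weight of [W].

Several ideas come from earlier work. Ordered gauge products and frequency envelopes are due to Tao [Tao]. Microlocal gauges that exploit high dimension appear in Rodnianski–Tao [RT], and balanced cubic errors in [AIT]. Interaction Morawetz estimates [CKSTT, PV] were brought to quasilinear problems by Ifrim–Tataru [IT]. Recently Ifrim–Pineau–Tataru [IPT] used related ideas to reach critical regularity for gravity water waves, which have no nontrivial three-wave resonances.

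## 2. The a priori estimate

After a linear change of variables, $g^{0j}(0)=0$ and $g^{jk}(0)=\delta^{jk}$. Write $g(U)\partial\nabla=2g^{0j}(U)\partial_t\partial_j+g^{jk}(U)\partial_j\partial_k$. We treat (1) together with its linearization
$$\partial_t^2v=g(u)\partial\nabla v+g'(u)[v]\partial\nabla u+2q(u)(\partial u,\partial v)+q'(u)[v](\partial u,\partial u).\tag{2}$$

Let $\mathbb A_k=\{2^{-k}\le|\xi|\le2^k\}$ and $\langle z\rangle=1+|z|$. Frequencies $\lambda,\mu,\nu$ are dyadic. We write $f_\nu=P_\nu f=\varphi(D/\nu)f$, where $\varphi$ is real, radial and supported in $\mathbb A_1$, and $\sum P_\nu=1$. Set
$$\phi=(u,v),\qquad\phi^{(\nu)}=(u_\nu,\nu^{-1}v_\nu),\qquad\mathbf u_\nu=(\phi^{(\nu)},\nu^{-1}\partial_t\phi^{(\nu)}).$$

Fix a positive sequence with $\sum c_\nu=1$ and $c_{r\nu}\le\max(r^{1/2},r^{-3})c_\nu$. For $\epsilon>0$ put $e_\nu=\epsilon c_\nu\nu^{-n/2}$. Define the weights
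$$\omega_\mu^2=\sum_\nu\omega_{\mu,\nu}^2,\qquad\omega_{\mu,\nu}^2=c_\nu^{-1}\nu^{n-2}\,(\mu^{-1}+|\cdot|)^{-3}*|\mathbf u_\nu|^2,$$
and, on $[0,T]\times\mathbb R^n$, the norms
$$S_\nu=\|\mathbf u_\nu\|_{L^\infty L^2}+\epsilon^{-1/2}\|\omega_\nu\mathbf u_\nu\|_{L^2L^2}.$$

**Proposition 3.** *Let $\epsilon$ be small and let $(u,v)$ be a smooth solution of (1), (2) on $[0,T]$. If $S_\nu\le e_\nu$ for all $\nu$, then*
$$S_\nu\lesssim\|\mathbf u_\nu(0)\|_2+\epsilon^{1/2}e_\nu .$$

All constants are independent of $\epsilon$, $T$ and $(c_\nu)$. We assume the hypotheses of Proposition 3 through Section 6. They are invariant under $(u,v)\mapsto(u,\mu^{-1}v)(t/\mu,x/\mu)$ and $c_\nu\mapsto c_{\mu\nu}$. This rescaling takes frequency $\mu$ to $1$, and $\mu^{-1/2}\omega_\mu$ to $\omega_1$.

### Pointwise majorants

Put
$$\alpha=\frac{n+1}2,\qquad s=n-5 .$$
The assumption $n\ge17$ means that $s-3\ge\alpha$. Define local masses by
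$$[f]_{\nu,\beta}(x)^2=\int\langle z\rangle^{-2\beta}|f(x+z/\nu)|^2dz .$$
For $\vartheta\in C_c^\infty$ and any $\beta$, we have $|\vartheta(D/\nu)f|\lesssim[f]_{\nu,\beta}$. Convolving the kernels gives
$$[[f]_{\nu,\alpha}]_{\mu,\alpha}\lesssim[f]_{\mu\wedge\nu,\alpha},\qquad (R+|\cdot|)^{-3}*[f]_{\nu,\alpha}^2\lesssim(R+\nu^{-1}+|\cdot|)^{-3}*|f|^2.\tag{3}$$

Let $\gamma(r)=\min(r^n,r^{n/2-2})$, so that
$$\gamma(r)e_{r\mu}\le\min(r^{n/2-3},r^{-3/2})\,e_\mu.\tag{4}$$
From now on $U$ ranges over a small fixed ball about $0\in\mathbb R^N$. Define
$$u_\mu^*=\sum_\nu\gamma(\nu/\mu)[\mathbf u_\nu]_{\mu\wedge\nu,\alpha},\qquad m_\nu=[u_\nu^*]_{\nu,3/2},\qquad\Lambda_\nu(\cdot,U)=|u_{\le\nu}-U|+\nu^{-1/2}\omega_\nu .$$

**Lemma 4.**

(a) $\|u_\mu^*\|_{L^\infty L^2}+\epsilon^{-1/2}\|\omega_\mu u_\mu^*\|_{L^2L^2}\lesssim e_\mu$. *Also $[u_\nu^*]_{\mu,\alpha}\lesssim(\nu/\mu)^{2-n/2}u_\mu^*$ for $\nu\gtrsim\mu$.*

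(b) $|\mathbf u_\nu|\lesssim u_\nu^*\lesssim m_\nu\lesssim\epsilon c_\nu$, *and*
$$\Big(\sum_{\nu\le\mu}\nu^{1/2}m_\nu\Big)^2\le\sum_{\nu\le\mu}c_\nu^{-1}\nu m_\nu^2\lesssim\omega_\mu^2\lesssim\epsilon^2\mu .$$

(c) $\omega_\nu\le\omega_\mu\le(\mu/\nu)^{3/2}\omega_\nu$ *for $\nu\le\mu$. Translation by $z/\nu$ increases $\omega_\nu,m_\nu,\Lambda_\nu$ by a factor at most $C\langle z\rangle^{3/2}$, and $u_\nu^*$ by a factor at most $\langle z\rangle^\alpha$.*

*Proof.* Part (a) follows from (3), (4) and the monotonicity of $\gamma(r)r^{2-n/2}$. Part (c), except for $\Lambda_\nu$, is immediate from the definitions. It gives $u_\nu^*\lesssim m_\nu\le\nu^{n/2}\|u_\nu^*\|_2\lesssim\epsilon c_\nu$.

For $\nu\le\mu$,
$$[\mathbf u_{r\nu}]_{\nu,3/2}\le\nu^{-1/2}r^{1-n/2}c_{r\nu}^{1/2}\,\omega_{\mu,r\nu}.\tag{5}$$
With (3), this gives $c_\nu^{-1/2}\nu^{1/2}m_\nu\lesssim\sum_r\min(r,r^{-3/4})\omega_{\mu,r\nu}$. Young's inequality yields the middle inequality in (b). The last follows from $\omega_{\mu,\nu}^2\lesssim\epsilon^2c_\nu\nu^{-2}(\mu\wedge\nu)^3$.

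Finally, let $\nu'\le\nu$ and $\rho=\nu'|z|/\nu$. Then
$$|u_{\nu'}(x+z/\nu)-u_{\nu'}(x)|\lesssim(\rho+\rho^{3/2})m_{\nu'}(x).$$
By (b), these terms sum to $O(\langle z\rangle^{3/2}\nu^{-1/2}\omega_\nu)$. This proves the claim for $\Lambda_\nu$. ∎

By (c), products of these majorants are stable under averaging against rapidly decreasing kernels at their own or finer scales. We use this without comment.

## 3. Freezing the coefficients

Let $\Box_U=\partial_t^2-g(U)\partial\nabla$ and $p_\pm(U,\xi)=-g^{0j}(U)\xi_j\pm|\xi|_U$. Define half-waves by
$$\Pi_U^\pm f=\pm\frac{i}{2|D|_U}\big(\partial_t+ip_\mp(U,D)\big)f .$$
They satisfy
$$f=\sum_\pm\Pi_U^\pm f,\qquad\partial_tf=-i\sum_\pm p_\pm\Pi_U^\pm f,\qquad(\partial_t+ip_\pm)\Pi_U^\pm f=\pm\frac i{2|D|_U}\Box_Uf.\tag{6}$$
For real $f$, the two half-waves are complex conjugates.

Through Section 5 we work at frequency 1, and write $\omega,u^*,\Lambda$ for $\omega_1,u_1^*,\Lambda_1$. Let $\nu_0=2^{-10}$ and
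$$\bar\phi=(\bar u,\bar v)=P_{\le\nu_0}\phi,\qquad\phi^h=\phi-\bar\phi,\qquad\phi-U=(u-U,v),\qquad Jf=(f,\partial f,\partial\nabla f).$$
By Lemma 4,
$$|\partial\bar u|\lesssim\omega,\qquad|\nabla^kJ(\bar\phi-U)|\lesssim_k\Lambda,\qquad\Lambda(x+z,\bar u(x))\lesssim\langle z\rangle^{3/2}\omega(x).\tag{7}$$

Taylor expansion of (1) and (2) gives $\Box_U\phi=\mathcal Q_U(\phi-U)+\mathcal C_U(\phi-U)$, with quadratic part
$$\mathcal Q_U(\phi-U)=g'(U)[u-U]\,\partial\nabla\phi+\Big(q(U)(\partial u,\partial u),\ g'(U)[v]\partial\nabla u+2q(U)(\partial u,\partial v)\Big).$$
The remainder $\mathcal C_U$ is a sum of products of three components of $J(\phi-U)$, with coefficients smooth in $(u,U)$.

**Lemma 5.** *For $\vartheta\in C_c^\infty(\mathbb R^n\setminus0)$ we have $|\vartheta(D)\mathcal C_U|\lesssim\Lambda^2u^*$ and $|\vartheta(D)\Box_U\phi|\lesssim\Lambda u^*$. By scaling,*
$$|\Box_U\phi^{(\nu)}|\lesssim\nu^2\Lambda_\nu u_\nu^*.\tag{8}$$

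*Proof.* First,
$$|\mathcal C_U(\phi-U)-\mathcal C_U(\bar\phi-U)|\lesssim(\Lambda+|J\phi^h|)^2|J\phi^h|.$$
Let $B$ be a unit ball. Bernstein's inequality in its local form and (5) give, with majorants evaluated at the center of $B$,
$$\|J\phi^h\|_{L^4(B)}\lesssim\sum_{\nu>\nu_0}\nu^{3+n/4}[\mathbf u_\nu]_{1,\alpha}\lesssim\sum_{\nu>\nu_0}\nu^{4-n/4}\omega\lesssim\omega,\qquad\|J\phi^h\|_{L^2(B)}\lesssim u^*.$$
So the difference is $O(\Lambda^2u^*)$ in $L^1(B)$, which suffices.

For $\mathcal C_U(\bar\phi-U)$, write $\vartheta(D)=\tilde\vartheta(D)\nabla^{3(n+1)}$. Each resulting term has at least three factors $\nabla^kJ(\bar\phi-U)$, whose orders $k$ sum to $3(n+1)$. For $k\ge1$ such a factor is at most
$$C\sum_{\nu\le1}\nu^k\min(1,\nu^{-n}u^*)\lesssim(u^*)^{\min(1,k/(n+1))}.$$
Bound the two factors of lowest order by $\Lambda$. The others have total order at least $n+1$, so their product is $O(u^*)$.

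The same argument with two factors bounds $\vartheta(D)\mathcal Q_U$ by $\Lambda u^*$. ∎

## 4. Normal forms

For a symbol $a(t,x,\xi)$, let $\|a\|_l$ be its $H^l_\xi$ norm. This is a function of $(t,x)$, and $O_l(\cdot)$ refers to this norm. The operator $\partial$ always acts in $(t,x)$. Write $a=\int\check a(z)e^{iz\cdot\xi}dz$, so that $a(x,D)f(x)=\int\check a(x,z)f(x+z)dz$. Cauchy–Schwarz and Lemma 4(a) give
$$\int|\check a(x,z)|\langle z\rangle^ku^*(x+z)\,dz\lesssim\|a\|_l\,u^*(x)\qquad\text{if }l-k\ge\alpha.\tag{9}$$

Fix the following smooth real cutoffs:

- a radial multiplier $\tilde P$, equal to 1 on $\mathbb A_3$ and supported in $\mathbb A_4$;
- a function $\chi$, equal to 1 on $\mathbb A_4$ and supported in $\mathbb A_5$;
- a symbol $p(U,\xi)$, compactly supported in $\xi$ and equal to $p_+$ on $\mathbb A_6$.

Let $\psi_U^\pm=\Pi_U^\pm\tilde P\phi$. These functions and their $U$-derivatives are $O(u^*)$. The notation $\operatorname{Op}(a)\psi^\pm$ means $a(x,D)\psi_U^\pm(x)$ evaluated at $U=\bar u(t,x)$. Set
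$$\mathcal P_U=\partial_t+ip(U,D),\qquad\mathcal P=\partial_t+iH,$$
$$Hf(x)=\frac12\int\big(\check p(\bar u(x),z)+\check p(\bar u(x+z),z)\big)f(x+z)\,dz .$$
The operator $H$ is bounded and self-adjoint.

Let $\Delta_zG=G(x+z)-G(x)$. For symbols supported in $\mathbb A_5$ and $\iota=\pm$, define
$$\mathcal L_U^\iota G=\big(\partial_t+ip(U,\xi+D_x)-ip_\iota(U,\xi)\big)G=\partial_tG+i\int\check p(U,z)e^{iz\cdot\xi}\Delta_zG\,dz+i(p_+-p_\iota)G .$$
We write $\mathcal L^\iota$ when $U=\bar u(t,x)$, and $\mathcal L=\mathcal L^+$.

For input signs $\iota,\kappa$, the resonance functions $\Omega_\pm=p_\pm(\xi+\eta)-p_\iota(\xi)-p_\kappa(\eta)$ satisfy
$$\Omega_\pm=\pm|\xi+\eta|_U-\iota|\xi|_U-\kappa|\eta|_U,\qquad\frac1{\Omega_+}=\frac{\Omega_-}{d},\qquad d=2\big(\iota\kappa|\xi|_U|\eta|_U-\langle\xi,\eta\rangle_U\big).\tag{10}$$

**Lemma 6.** *Let $\mathcal K=\vartheta(U,\xi,\eta)/d$, with $\vartheta$ smooth and compactly supported in $\{\xi\neq0,\eta\ne0\}$. If $l,\beta\ge0$ and $l+\beta<n-3$, then*
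$$\Big\|\int\mathcal K(U,\xi,\eta/\nu)e^{ix\cdot\eta}\hat f(\eta)\,d\eta\Big\|_l\lesssim[f]_{\nu,\beta}(x).$$
*The same holds for $\partial_U\mathcal K$.*

*Proof.* We may take $\nu=1$ and $x=0$. The claim is then boundedness from $H^{-\beta}_\eta$ to $H^l_\xi$. Let $\theta$ be the angle between $\iota\xi$ and $\kappa\eta$. The function $d$ vanishes to second order on $\{\theta=0\}$, a set independent of $U$, and $|d|\sim\theta^2$. Thus the $(\xi,\eta)$-derivatives of order $k$ of $\mathcal K$ and $\partial_U\mathcal K$ are $O(\theta^{-2-k})$.

Decompose dyadically in $\theta$. By Schur's test, each piece maps $H^{-\beta}$ to $H^l$ with norm $O(\theta^{n-3-l-\beta})$ when $l,\beta$ are integers. Interpolate and sum. ∎

We use Lemma 6 with $(l,\beta)=(s,3/2)$ and $(s-2,3)$.

A *unit piece* at frequency $\nu$ is a component of $\nu^{-k}\nabla^k\mathbf u_\nu$ with $k\le2$. By (6), it splits as $f=f_U^++f_U^-$, where $f_U^\kappa$ is a smooth multiplier at scale $\nu$ applied to $\Pi_U^\kappa\phi^{(\nu)}$. By (8),
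$$|f_U^\kappa|+|\partial_Uf_U^\kappa|\lesssim u_\nu^*,\qquad|(\partial_t+ip_\kappa(U,D))f_U^\kappa|\lesssim\nu\Lambda_\nu u_\nu^*.\tag{11}$$

**Lemma 7.** *Let $f$ be a unit piece at frequency $\nu\le\nu_0$, let $y\in\mathbb R^n$, and let $\vartheta(U,\xi)$ be smooth and supported in $\mathbb A_5$. There is a symbol $G$ with*
$$\mathcal L^\iota G=\vartheta(\bar u(x),\xi)f(x+y)+O_{s-2}\big(\nu^{-1/2}\langle\nu y\rangle^3m_\nu\omega\big),\qquad\nu\|G\|_s+\|\partial G\|_s\lesssim\langle\nu y\rangle^{3/2}m_\nu .$$
*If $\iota=-$, then also $\|G\|_s\lesssim\langle\nu y\rangle^{3/2}m_\nu$.*

*Proof.* Let $G=\mathbb G(U')$, where $U'=u_{\le\nu}(t,x)$ and
$$\mathbb G(U)=\sum_\kappa\int e^{i(x+y)\cdot\eta}\,\frac{\vartheta(U,\xi)\,\Omega_-}{i\,d}\,\hat f_U^\kappa(\eta)\,\frac{d\eta}{(2\pi)^n}.\tag{12}$$
The numerator $\Omega_-$ is uniformly smooth in $(U,\xi,\eta/\nu)$. If $\iota=-$, it is $O(\nu)$ together with all its derivatives in these variables. Since $d$ has degree one in $\eta$, Lemma 6 and (11) give the size bounds. They also give $\|\partial_U\mathbb G\|_s\lesssim\nu^{-1}m_\nu(x+y)$.

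By (10), $\mathcal L_U^\iota\mathbb G(U)-\vartheta(U,\xi)f(x+y)$ equals (12) with $f_U^\kappa$ replaced by $(\partial_t+ip_\kappa)f_U^\kappa$. Now
$$\Lambda_\nu(x+y+z/\nu,U')\lesssim\nu^{-1/2}\langle\nu y\rangle^{3/2}\langle z\rangle^{3/2}\omega(x).$$
So (11) and Lemma 6 with $(s-2,3)$ give the stated bound for this error at $U=U'$.

There are two further errors. The dependence of $U'$ on $(t,x)$ costs $|\partial u_{\le\nu}|\,\|\partial_U\mathbb G\|_s$. Replacing $U'$ by $\bar u(x)$ in $\mathcal L_U^\iota$ and $\vartheta$ costs $|\bar u-u_{\le\nu}|\,m_\nu(x+y)$. By Lemma 4(b), both are $O(\nu^{-1/2}\omega\,m_\nu(x+y))$. ∎

Call a function *negligible* if it equals $\mathcal Pr+O(\omega^2u^*)$ for a *correction* $r=O(\omega u^*)$.

**Lemma 8.** *Let $(l,k)=(s,3/2)$ or $(s-1,0)$, and suppose $\|b\|_l\lesssim1$ and $\|\partial b\|_{l-1}\lesssim\omega$. Then $\int\check b(x,z)f_z(x)\,dz$ is negligible in each of the following cases.*

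(i) *There are functions $\mathcal R_z(U;t,x)$ with $|\mathcal R_z|+|\partial_U\mathcal R_z|\lesssim\langle z\rangle^k\omega(x)u^*(x+z)$ such that, at $U=\bar u(x)$,*
$$f_z=\mathcal P_U\mathcal R_z+O\big(\langle z\rangle^{k+3/2}\omega(x)^2u^*(x+z)\big).$$

(ii) *$f_z(x)=(\ell_z(x,D)\psi_U^\iota)(x+z)$ at $U=\bar u(x)$, where*
$$\ell_z=\mathcal L^\iota G_z+O_{s-2}(\langle z\rangle^{k+3/2}\omega^2),\qquad\|G_z\|_s\lesssim\langle z\rangle^k\omega .$$

*The correction is linear in $b$ and is $O(\|b\|_{l-1}\omega u^*)$.*

*Proof.* (i) Take $r=\int\check b(x,z)\mathcal R_z(\bar u(x);x)\,dz$. In computing $\mathcal Pr$ at a point, freeze $b$, the parameter $\bar u$, and the coefficients of $H$ at that point. Each replacement produces one more factor $\omega$. All the errors are bounded by (9), because $l-k-3/2\ge\alpha$. The bound on $r$ also follows from (9).

(ii) Take $\mathcal R_z=(G_z(x,D)\psi_U^\iota)(x+z)$. By (6), $\mathcal P_U\mathcal R_z$ equals $((\mathcal L_U^\iota G_z)(x,D)\psi_U^\iota)(x+z)$ plus a term containing $\Box_U\tilde P\phi$. Lemma 5, (7) and (9) bound that term as required in (i). ∎

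## 5. Renormalization

**Lemma 9.** *There is a smooth $B(U,\xi)$, supported in $\mathbb A_5$, with the following property. Let $a$ be a matrix symbol supported in $\mathbb A_2$, with $\|a\|_s\lesssim1$ and $\|\partial a\|_{s-1}\lesssim\omega$. Then, modulo a negligible term,*
$$\mathcal P\operatorname{Op}(a)\psi^+=\operatorname{Op}\Big(\mathcal La-\partial_Up_+(\bar u,\xi)[\partial_j\bar u]\,\partial_{\xi_j}a+a\,B(\bar u,\xi)[\partial\bar u,\bar v]\Big)\psi^+ .\tag{13}$$
*The correction is linear in $a$ and is $O(\|a\|_{s-1}\omega u^*)$.*

*Proof.* Fix $(t,x)$. Put $U=\bar u(t,x)$ and $b=ia/(2|\xi|_U)$. Expanding to first order in $\Delta_z\bar u$ and using (6), we find
$$\begin{aligned}\mathcal P\operatorname{Op}(a)\psi^+={}&\operatorname{Op}(\mathcal La)\psi^++b(x,D)\Box_U\phi+\operatorname{Op}(a)\partial_U\psi^+[\partial_t\bar u]\\&+i\int\operatorname{Op}(ae^{iz\cdot\xi})\big(\check p\,\partial_U\psi^++\tfrac12\partial_U\check p\;\psi^+\big)[\Delta_z\bar u]\,dz+O(\omega^2u^*).\end{aligned}\tag{14}$$
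By (6), $\partial_U\psi^+$ is a sum of smooth multipliers applied to $\psi^\pm$.

Consider $b(x,D)\Box_U\phi$. The cubic part contributes $O(\omega^2u^*)$, by Lemma 5, (7) and (9). The term $\mathcal Q_U(\bar\phi-U)$ contributes nothing, by frequency support. The high–high and low–high quadratic terms remain.

*High–high terms.* The function $\tilde P\mathcal Q_U(\phi^h)$ is a sum of terms $\nu^j\vartheta(U)\tilde P(ff')$. Here $j\le3$, and $f,f'$ are unit pieces at frequencies $\nu\sim\nu'>\nu_0$. Split $f,f'$ into half-waves and insert the bilinear multiplier $1/(i\Omega_+)$. Call the result $\mathcal R^{(\nu)}(U)$.

In (10), each of the three terms of $\Omega_-$ is a multiplier of size $O(\nu)$ acting on one input or on the output. By Lemma 6 and Cauchy–Schwarz, the bilinear operator with symbol $1/d$ is bounded pointwise by $\nu^{-2}[f]_{\nu,l}[f']_{\nu,\beta}$. Lemma 4 gives $m_\nu\lesssim\nu\omega$, $\Lambda_\nu\lesssim\nu\Lambda$ and $[u_\nu^*]_{1,\alpha}\lesssim\nu^{2-n/2}u^*$. With (11) we obtain
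$$|\mathcal R^{(\nu)}|+|\partial_U\mathcal R^{(\nu)}|\lesssim\nu^{5-n/2}\omega u^*,\qquad\big|\mathcal P_U\mathcal R^{(\nu)}-\nu^j\vartheta\tilde P(ff')\big|\lesssim\nu^{7-n/2}\Lambda\omega u^*.$$
Here we use $(l,\beta)=(s-2,3)$ when the equation falls on $f'$, and $(s,3/2)$ otherwise. Both bounds are summable. Lemma 8(i), with $\mathcal R_z=\sum_\nu\mathcal R^{(\nu)}(x+z)$, shows that these terms are negligible.

*Low–high terms.* By (6), these are finite sums of
$$\int\check b(x,z)\,\ell(x+z)\,\big(\vartheta(U,D)\psi_U^\iota\big)(x+z)\,dz,\tag{15}$$
where $\ell$ is a component of $J(\bar\phi-U)$. Define the *principal part* of $\ell(x+z)$ to be

- $z\cdot\nabla\bar u(x)$, for $\ell=\bar u-U$;
- $\ell(x)$, for $\ell=\partial\bar u$ or $\bar v$;
- zero, for $\ell=\partial\nabla\bar u$, $\partial\bar v$ or $\partial\nabla\bar v$.

The frequency-$\nu$ part of the remainder is a finite sum of integrals $\int f(x+y)\,d\tau(y)$. Here $f$ is a unit piece and $\tau=\tau_{\nu,z}$ is a measure supported in $|y|\le|z|$, with
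$$\int\langle\nu y\rangle^{3/2}\,d|\tau|\lesssim(\nu\langle z\rangle)^{3/2}.$$
To see this, use Taylor's formula when $\nu|z|\le1$, and treat the terms separately when $\nu|z|>1$.

Integrate the symbols of Lemma 7 against $\tau$ and sum in $\nu$. By Lemma 4(b), this produces $G_z$ with $\|G_z\|_s\lesssim\langle z\rangle^{3/2}\omega$ and with error $O_{s-2}(\langle z\rangle^3\omega^2)$. So the remainders in (15) are negligible, by Lemma 8(ii).

In the integral in (14) we may likewise replace $\Delta_z\bar u$ by $z\cdot\nabla\bar u$. Indeed, apply Lemma 8(ii) with $k=0$ for each fixed $z$, and integrate using the rapid decay of $\check p$.

*Principal parts.* Apart from $\operatorname{Op}(\mathcal La)\psi^+$, every remaining term has the form $\ell(x)\operatorname{Op}(a\vartheta)\psi^\iota$ or $\ell(x)\operatorname{Op}(\partial_\xi a\,\vartheta)\psi^\iota$, where $\ell$ is a component of $(\partial\bar u,\bar v)$. Thus $\ell=\sum_{\nu\le\nu_0}\nu f_\nu$ with unit pieces $f_\nu$. For $\iota=-$, the last bound in Lemma 7 and Lemma 8(ii) show that these terms are negligible.

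For $\iota=+$, derivatives of $a$ arise only from $g'(U)[z\cdot\nabla\bar u]\,\partial\nabla\tilde P\phi$. Differentiating the identity $p_+^2+2g^{0j}\xi_jp_+-g^{jk}\xi_j\xi_k=0$ in $U$ shows that the corresponding multiplier in (15) is $\vartheta=-2|\xi|_U\partial_Up_+$. Multiplication of $\check b$ by $z_j$ corresponds to $-i\partial_{\xi_j}b$. This gives the second term in (13). The other terms define $B$. ∎

### The ordered product

For $\nu\le\nu_0$, Lemma 7 provides symbols $\tilde W_\nu=(\tilde W_{\nu,j})$ and $Z_\nu$ with
$$\mathcal L\tilde W_{\nu,j}=\chi\,\partial_Up_+[\partial_ju_\nu]+O_{s-2}(\nu^{1/2}m_\nu\omega),\qquad\mathcal LZ_\nu=-B[\partial u_\nu,v_\nu]+O_{s-2}(\nu^{1/2}m_\nu\omega).\tag{16}$$
In formula (12) for $\tilde W_\nu$, replace $\Omega_-$ by $-2|\xi|_U$. This gives
$$W_{\nu,j}=\chi(\xi)\sum_\kappa\int e^{ix\cdot\eta}\,\frac{|\xi|_U\,\eta_j\,\partial_Up_+(U,\xi)\big[\widehat{\Pi_U^\kappa u_\nu}(\eta)\big]}{\langle\xi,\eta\rangle_U-\kappa|\xi|_U|\eta|_U}\,\frac{d\eta}{(2\pi)^n},\qquad U=u_{\le\nu}(t,x).$$
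The two summands are complex conjugates, so $W_\nu$ is a *real* vector field. Apart from the cutoff $\chi$, it is *homogeneous of degree one* in $\xi$. Since $\Omega_-+2|\xi|_U=O(\nu)$, the proof of Lemma 7 gives
$$\|(W_\nu,Z_\nu)\|_s+\nu^{-1}\|\partial(W_\nu,Z_\nu)\|_s+\nu^{-1}\|\tilde W_\nu-W_\nu\|_s\lesssim m_\nu.\tag{17}$$

At each $(t,x)$, define
$$\Phi_\nu(\xi)=\xi+W_\nu(\xi),\qquad T_\nu f=(f\circ\Phi_\nu)(1+Z_\nu).$$
For integers $1\le k\le s$,
$$\|T_\nu f\|_k\le(1+Cm_\nu)\|f\|_k,\qquad\|T_\nu f-f\|_{k-1}+\nu^{-1}\|(\partial T_\nu)f\|_{k-1}\lesssim m_\nu\|f\|_k.\tag{18}$$
The first bound holds in $L^2$ by a change of variables. It extends to $H^k$ by induction, using $\nabla(f\circ\Phi_\nu)=(\nabla f\circ\Phi_\nu)(1+\nabla W_\nu)$ and the product bound $H^{s-1}\cdot H^{k-1}\subset H^{k-1}$. The second follows from the chain rule and the formula $f\circ\Phi_\nu-f=\int_0^1W_\nu\cdot(\nabla f)(\xi+\tau W_\nu)\,d\tau$.

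The operator $f\mapsto f\circ\Phi_\nu^{-1}$ also satisfies (18). The first bound follows by the same induction. The second follows from the formulas for the difference and the derivative of an inverse operator.

Let $a_0\in H^s$ be scalar and supported in $\mathbb A_1$. Set
$$a^{\le\nu}=\lim_{\nu'\to0}T_\nu T_{\nu/2}\cdots T_{\nu'}a_0,\qquad a=a^{\le\nu_0}.$$
Since $\sum m_\nu\lesssim\epsilon$, the limit exists in $H^{s-1}$ and is supported in $\mathbb A_2$. For $k=s-1,s$, (18) gives $\|a^{\le\nu}\|_k\lesssim\|a_0\|_k$, $\|a-a_0\|_{k-1}\lesssim\epsilon\|a_0\|_k$, and
$$\|a-a^{\le\nu}\|_{k-1}\lesssim\|a_0\|_k\sum_{\nu<\nu'\le\nu_0}m_{\nu'},\qquad\|\partial a^{\le\nu}\|_{k-1}\lesssim\|a_0\|_k\sum_{\nu'\le\nu}\nu'm_{\nu'}.\tag{19}$$

**Proposition 10.** *There is a function $w[a_0]$, linear in $a_0$, such that*
$$|w[a_0]-\operatorname{Op}(a)\psi^+|\lesssim\|a_0\|_{s-1}\,\omega u^*,\qquad|\mathcal Pw[a_0]|\lesssim\|a_0\|_s\,\omega^2u^*.$$

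*Proof.* Normalize $\|a_0\|_s=1$. Let $W,\tilde W,Z$ denote the sums over $\nu\le\nu_0$. We have
$$\partial a=\sum_\nu T_{\nu_0}\cdots T_{2\nu}(\partial T_\nu)a^{\le\nu/2}.$$
By (17)–(19), the $\nu$-th term equals
$$\partial W_\nu\cdot\nabla_\xi a+a\,\partial Z_\nu+O_{s-2}\Big(\nu m_\nu\sum_{\nu\le\nu'\le\nu_0}m_{\nu'}\Big).$$
The errors sum to at most $C(\sum\nu^{1/2}m_\nu)^2\lesssim\omega^2$. Hence
$$\partial a=\partial W\cdot\nabla_\xi a+a\,\partial Z+O_{s-2}(\omega^2).$$

Integrating along a segment, and using $\|\partial a\|_{s-1}\lesssim\omega$, gives the same identity with $\Delta_z$ in place of $\partial$. Its error is $O_{s-2}(\langle z\rangle^C\omega^2)$. Therefore
$$\mathcal La=\mathcal LW\cdot\nabla_\xi a+a\,\mathcal LZ+O_{s-2}(\omega^2).$$
By (16), the symbol on the right of (13) is $\mathcal L(W-\tilde W)\cdot\nabla_\xi a+O_{s-2}(\omega^2)$. By (17), $\|W-\tilde W\|_s\lesssim\omega$. So Lemma 8(ii), with $b=\nabla_\xi a$, shows that $\mathcal P\operatorname{Op}(a)\psi^+$ is negligible. Subtract the correction to obtain $w[a_0]$. ∎

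Scaling back to frequency $\mu$ gives $w_\mu[a_0]$, a self-adjoint operator $H_\mu$, and $\bar u_\mu=u_{\le\nu_0\mu}$. For $w_\mu=w_\mu[\varphi]$,
$$w_\mu=\Pi_0^+\phi^{(\mu)}+O(\epsilon u_\mu^*),\qquad|(\partial_t+iH_\mu)w_\mu|\lesssim\omega_\mu^2u_\mu^*.\tag{20}$$
Thus $\big|\frac d{dt}\|w_\mu\|_2^2\big|\lesssim\|\omega_\mu u_\mu^*\|_2^2$. Since $\phi$ is real, $\|\mathbf u_\mu\|_2\sim\|\Pi_0^+\phi^{(\mu)}\|_2$. Lemma 4(a) now yields the energy estimate
$$\|\mathbf u_\mu\|_{L^\infty L^2}\lesssim\|\mathbf u_\mu(0)\|_2+\epsilon^{1/2}e_\mu.\tag{21}$$

The cutoff $\chi$ equals 1 on all orbits that matter in this construction. We may therefore regard $\Phi_\nu$ as a homogeneous map of $\mathbb R^n$. By the formula for $W_\nu$, **this map does not depend on $\mu$**. This fact is essential in the next section.

## 6. The interaction Morawetz estimate

**Proposition 11.** *For $\lambda\le\mu$,*
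$$\int_0^T\!\!\iint\frac{|\mathbf u_\mu(x)|^2|\mathbf u_\lambda(y)|^2}{(\lambda^{-1}+|x-y|)^3}\,dx\,dy\,dt\lesssim\lambda^2e_\mu^2e_\lambda^2 .$$

This implies
$$\|\omega_\mu\mathbf u_\mu\|_{L^2L^2}^2\lesssim e_\mu^2\sum_\nu c_\nu^{-1}\nu^ne_\nu^2=\epsilon^2e_\mu^2 .$$
Together with (21), it proves Proposition 3.

*Proof of Proposition 11.* Let $X=x-y$ and $h=(R^2+|X|^2)^{1/2}$. Subscripts on $h$ denote $X$-derivatives, subscripts on $p$ denote $\xi$-derivatives, and repeated indices are summed. Put
$$\Psi=w_\mu(x)\otimes w_\lambda(y),\qquad\Psi^*=u_\mu^*(x)u_\lambda^*(y),\qquad V_j=p_j(\bar u_\mu(x),D_x/\mu)-p_j(\bar u_\lambda(y),D_y/\lambda),$$
$$I_{\mu\lambda}(R)=\int_0^T\!\!\iint h^{-3}\big(R^2|V\Psi|^2+\lambda^{-2}|\mathbf u_\mu(x)|^2|\mathbf u_\lambda(y)|^2\big).$$

Let $R_0\ge2/\nu_0$ be a large constant. Let $K^2$ be the supremum of $I_{\mu\lambda}(R)/(e_\mu e_\lambda)^2$ over all $\lambda\le\mu$ and $R\ge R_0/\lambda$. It is finite: $I_{\mu\lambda}(R)\lesssim T\lambda e_\mu^2\|u_\lambda^*\|^2_{L^\infty L^2}$, and for a smooth solution $\|u_\lambda^*\|_2=O(\lambda^{-n})$ as $\lambda\to\infty$. We must show that $K\lesssim1$.

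Rescale so that $\lambda=1$, and fix $R\ge R_0$. In what follows, constants are independent of $R_0$, and $\|\cdot\|$ is the norm of $L^2_{t,x,y}$. Write
$$e=e_\mu e_1,\qquad\mathbf H=H_\mu^x+H_1^y,\qquad E=(\omega_\mu(x)+\omega_1(y))\Psi^*.$$
By Lemma 4(a), $\|E\|\lesssim\epsilon^{1/2}e$. The letter $L$ denotes a dyadic number with $L\ge R/2$, and $\Sigma_L=\{L\le h<2L\}$.

### Step 1. Preliminary bounds

We claim
$$\|h^{-3/2}\Psi^*\|\lesssim Ke,\qquad\big\||V\Psi|+L^{-1}\Psi^*\big\|_{L^2(|X|\lesssim L)}\lesssim L^{1/2}Ke.\tag{22}$$
Expand $\Psi^*$ and use (3). A pair of frequencies $(\mu',\lambda')$ with minimum $\ell$ contributes at most
$$C\gamma(\mu'/\mu)\gamma(\lambda')\max(\ell,\ell^{-1/2})\,Ke_{\mu'}e_{\lambda'}.$$
Here we used the definition of $K$ with radius $R$ if $\ell\ge1$, and with radius $R/\ell$ if $\ell<1$. These terms are summable by (4), which proves the first bound. The second follows by taking radius $2L$.

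Freezing coefficients on scale $L$ will produce errors of size
$$\delta_L=\sum_{\nu\le\mu}\min(1,L\nu)m_\nu(x)+\sum_{\nu\le1}\min(1,L\nu)m_\nu(y)+\omega_\mu(x)+\omega_1(y).$$
Set $d_L=L^{-1/2}\|\delta_L\Psi^*\|$. Since $\sum_LL^{-1/2}\min(1,L\nu)\lesssim\nu^{1/2}$, Cauchy–Schwarz in $\nu$ and Lemma 4(b) give
$$\sum_Ld_L\lesssim\|E\|\lesssim\epsilon^{1/2}e.\tag{23}$$

Finally, let $A_{kl}=\mu^{-1}p_{kl}(\bar u_\mu(x),D_x/\mu)+p_{kl}(\bar u_1(y),D_y)$. Taylor expansion of $h_j$ in the kernel of $\mathbf H$ gives
$$i[\mathbf H,h_j]\Psi=h_{jk}V_k\Psi-\tfrac i2h_{jkl}A_{kl}\Psi+O(h^{-3}\Psi^*+h^{-1}E).\tag{24}$$
In particular, its norm on $\Sigma_L$ is $O(L^{-1/2}(Ke+d_L))$.

### Step 2. Differences of directions

Let $\mathcal H^k=H^k(S^{n-1};\mathbb R)$, regarded as a space of functions homogeneous of degree zero. For $F\in\mathcal H^s$ define
$$\mathbf\Psi[F]=w_\mu[\varphi F]\otimes w_1-w_\mu\otimes w_1[\varphi F].$$
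At each point $(t,x,y)$ this is a linear functional of $F$. Let $|\cdot|_{-k}$ denote the norm dual to $\mathcal H^k$. By Proposition 10,
$$|\mathbf\Psi|_{1-s}\lesssim\Psi^*,\qquad|(\partial_t+i\mathbf H)\mathbf\Psi|_{-s}+|(\partial_t+i\mathbf H)\Psi|\lesssim(\omega_\mu(x)^2+\omega_1(y)^2)\Psi^*.\tag{25}$$

At a point $(t,x_0)$, put
$$U_L=u_{\le1/L},\qquad\Xi_L=\lim_{\nu\to0}\Phi_\nu\circ\Phi_{2\nu}\circ\dots\circ\Phi_{1/L}.$$
The map $\Xi_L$ is homogeneous, and $\Xi_L-\mathrm{id}$ has Lipschitz constant $O(\epsilon)$.

For $\theta=\mu,1$, let $a_\theta(\xi)$ be the ordered product for $w_\theta$, restricted to frequencies $\nu\le1/L$ and evaluated at $(t,x_0)$. Replacing $\varphi$ by $\varphi F$ multiplies $a_\theta$ by $F\circ\Xi_L$, for both values of $\theta$. Let $\psi_\theta$ be the half-wave $\psi^+_{U_L}$ at frequency $\theta$, and set
$$\Psi_L=a_\mu(D_x/\mu)\psi_\mu\otimes a_1(D_y)\psi_1 .$$
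For $|x-x_0|+|y-x_0|\lesssim L$, Proposition 10, (19) and (9) give
$$\begin{aligned}\mathbf\Psi[F]&=\big(F\circ\Xi_L(D_x)-F\circ\Xi_L(D_y)\big)\Psi_L+O(\|F\|_{\mathcal H^{s-1}}\delta_L\Psi^*),\\ V\Psi&=\big(\nabla_\xi p_+(U_L,D_x)-\nabla_\xi p_+(U_L,D_y)\big)\Psi_L+O(\delta_L\Psi^*).\end{aligned}\tag{26}$$

We deduce that
$$\big\||\mathbf\Psi|_{1-s}\big\|_{L^2(\Sigma_L)}\lesssim L^{1/2}(Ke+d_L).\tag{27}$$
Tile $\mathbb R^n$ by cubes $Q$ of side $L$. For each cube, take $x_0$ to be its center, and let $\zeta_Q$ be a cutoff equal to 1 on $5Q$ and supported in $7Q$. For any symbol $b(\xi)$, Cauchy–Schwarz gives the pointwise bound
$$|\zeta_Qb(D/\theta)\psi_\theta|+|b(D/\theta)\zeta_Q\psi_\theta|+L\big|[\zeta_Q,b(D/\theta)]\psi_\theta\big|\lesssim\|b\|_{s-1}\big(1_{7Q}u_\theta^*+[1_{7Q}u_\theta^*]_{\theta,\alpha}\big).$$
So in both lines of (26) we may move $\zeta_Q(x)\zeta_Q(y)$ across all the multipliers. The error is bounded pointwise, uniformly over the unit ball of $\mathcal H^{s-1}$, by a function of $L^2$ norm $O(L^{-1}\|\Psi^*\|_{L^2(7Q\times7Q)})$.

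The two multipliers in (26) satisfy
$$\sup_{\|F\|_{\mathcal H^{s-1}}\le1}|F(\Xi_L\xi)-F(\Xi_L\eta)|\lesssim\Big|\frac\xi{|\xi|}-\frac\eta{|\eta|}\Big|\lesssim|\nabla_\xi p_+(U_L,\xi)-\nabla_\xi p_+(U_L,\eta)|.$$
Apply Plancherel's theorem for functions with values in the Hilbert space dual to $\mathcal H^{s-1}$. At each time this gives
$$\big\||\mathbf\Psi|_{1-s}\big\|_{L^2(5Q\times5Q)}\lesssim\big\||V\Psi|+(L^{-1}+\delta_L)\Psi^*\big\|_{L^2(7Q\times7Q)}.$$
Square, sum over $Q$, integrate in time and use (22). This proves (27).

### Step 3. The Morawetz functional

We choose $F$ so that $\mathbf\Psi[F]$ reproduces the relative velocity. Define
$$F_L^j(t,x_0)=\partial_{\xi_j}p_+(U_L,\cdot)\circ\Xi_L^{-1},\qquad F^j(t,x,y)=\sum_L\varphi(h/L)\,F_L^j(t,y),$$
where $\varphi$ is regarded as a function of the radius. The bounds (18) for composition with $\Phi_\nu^{-1}$ give $\|F_L^j\|_{\mathcal H^s}\lesssim1$ and
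$$L\|\partial F_L^j\|_{\mathcal H^{s-1}}+\|F_L^j-F_{2L}^j\|_{\mathcal H^{s-1}}\lesssim\sum_{\nu\le1/L}L\nu\,m_\nu .$$
Combining this with (26) at $x_0=y$, we obtain on $\Sigma_L$
$$\|F^j\|_{\mathcal H^s}\lesssim1,\qquad\|\partial_{t,x,y}F^j\|_{\mathcal H^{s-1}}\lesssim L^{-1}\delta_L,\qquad\mathbf\Psi[F^j]=V_j\Psi+O(\delta_L\Psi^*).\tag{28}$$

Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2_{x,y}$, and set
$$M(t)=\operatorname{Re}\langle h_j\Psi,\mathbf\Psi[F^j]\rangle .$$
Then $|M|\lesssim e^2$. To differentiate $M$, regard it as the pairing of $F^jh_j\Psi$ with $\mathbf\Psi$, and use the self-adjointness of $\mathbf H$. By (28), on $\Sigma_L$,
$$(\partial_t+i\mathbf H)(F^jh_j\Psi)=F^j\,i[\mathbf H,h_j]\Psi+F^jh_j(\partial_t+i\mathbf H)\Psi+O_{\mathcal H^{s-1}}(L^{-1}\delta_L\Psi^*).$$

There are three errors after integration in time.

- The source terms in (25) contribute $O(\|E\|^2)$.
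- The last term above contributes $O(\sum_Ld_L(Ke+d_L))$, by (27).
- Replacing $\mathbf\Psi[F^j]$ by $V_j\Psi$ in the main term costs $O(\sum_Ld_L(Ke+d_L))$, by (24) and (28).

With (23), we conclude that
$$\int_0^T\operatorname{Re}\langle i[\mathbf H,h_j]\Psi,V_j\Psi\rangle\,dt\lesssim(1+\epsilon^{1/2}K)\,e^2.\tag{29}$$

### Step 4. Positivity

Call a term *acceptable* if it is bounded by the integral of
$$h^{-1}E|V\Psi|+h^{-2}E\Psi^*+h^{-3}\big(|V\Psi|^2+|V\Psi|\Psi^*\big)+(\epsilon h^{-3}+h^{-4})(\Psi^*)^2 .$$
By (22) and the definition of $K$, the time integral of an acceptable term is
$$O\big((\epsilon^{1/2}K+(\epsilon+R_0^{-1})K^2)\,e^2\big).$$

Insert (24) into (29). The remainder in (24) is acceptable. Since $(h_{jk})\ge R^2h^{-3}$, the first term contributes at least $\|Rh^{-3/2}V\Psi\|^2$.

For the second term, note that $V_j$ and $A_{kl}$ have rapidly decreasing kernels, and their coefficients obey (7) at the appropriate scale. When applied to functions of size $O(\Psi^*)$, they are therefore symmetric and commute with each other, up to errors $O(E)$. Also
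$$[V_j,h_{jkl}]=-ih_{jklm}A_{jm}+O(h^{-4}),\qquad[A_{kl},h_{jkl}]=O(h^{-3}).$$
Hence, modulo acceptable terms,
$$\begin{aligned}\operatorname{Re}\big\langle-\tfrac i2h_{jkl}A_{kl}\Psi,V_j\Psi\big\rangle&=\operatorname{Re}\frac1{4i}\big\langle(V_jh_{jkl}A_{kl}-A_{kl}h_{jkl}V_j)\Psi,\Psi\big\rangle\\&=-\tfrac14\operatorname{Re}\langle h_{jklm}A_{jm}A_{kl}\Psi,\Psi\rangle .\end{aligned}\tag{30}$$
By (20), at an acceptable cost we may replace $\Psi$ here by $\Psi_0=\Pi_0^+\phi^{(\mu)}\otimes\Pi_0^+\phi^{(1)}$, and set $U=0$ in the operators.

For $U=0$ and $(\xi/\mu,\eta)\in\mathbb A_5\times\mathbb A_5$, the symbols are
$$V=\frac\xi{|\xi|}-\frac\eta{|\eta|},\qquad A=\frac{\pi_\xi}{|\xi|}+\frac{\pi_\eta}{|\eta|}=\Big(\frac1{|\xi|}+\frac1{|\eta|}\Big)\pi_\eta+O(|V|),$$
where $\pi_\eta$ is the projection onto $\eta^\perp$. Let $\Delta'$ be the Laplacian in the directions $\eta^\perp$, and let $b^2=R^2+(X\cdot\eta/|\eta|)^2$. Direct computation gives
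$$-\Delta'^2h=(n-2)(n-4)h^{-3}+6(n-4)b^2h^{-5}+15b^4h^{-7}\ge h^{-3}.$$
Consequently, for suitable constants $c,C>0$,
$$\varsigma:=-h_{jklm}A_{jm}A_{kl}+Ch^{-3}|V|^2-ch^{-3}\sim h^{-3}.$$

The symbol $\varrho=\chi(\xi/\mu)\chi(\eta)\varsigma^{1/2}$ is uniformly smooth in $(\xi/\mu,\eta)$, and $|\nabla_X^k\varrho|\lesssim h^{-3/2-k}$. Thus $\varrho(X,D)^*\varrho(X,D)-\varrho^2(X,D)$ has a rapidly decreasing kernel of size $O(h^{-4})$. Since $\varrho(X,D)^*\varrho(X,D)\ge0$, the expression (30) is at least $\frac c4\iint h^{-3}|\Psi_0|^2$, modulo acceptable terms.

Finally, $|\mathbf u_\theta|\lesssim[\Pi_0^+\phi^{(\theta)}]_{\theta,\alpha}$, by (6) and the reality of $\phi$. By (3), $\iint h^{-3}|\Psi_0|^2$ therefore controls the second term in $I_{\mu1}(R)$.

We have shown that the left side of (29) controls $I_{\mu1}(R)$, up to acceptable terms. Taking the supremum over $\mu$, $\lambda$ and $R$ gives
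$$K^2\lesssim1+\epsilon^{1/2}K+(\epsilon+R_0^{-1})K^2 .$$
Choose $R_0$ large and $\epsilon$ small. Then $K\lesssim1$. ∎

## 7. Proofs of the theorems

We use the classical theory [H, §6.4]. Smooth data have unique local smooth solutions, which depend smoothly on parameters and have finite speed of propagation. A solution continues as long as its derivatives of order at most two stay bounded.

### Proof of Theorem 1

For smooth, nonzero data $(u[0],v[0])$, define the envelope
$$b_\mu=\sum_\nu\min\big((\mu/\nu)^{1/2},(\mu/\nu)^{-3}\big)\big(|u[0]|_\nu+\nu^{-1}|v[0]|_\nu\big).$$
Take $c_\mu=b_\mu/\sum b_\nu$ and $\epsilon=C_1\sum b_\nu$, with $C_1$ a large constant. The sequence $(c_\mu)$ satisfies the conditions of Section 2.

Suppose that $\|u[0]\|_{\mathcal B}+\|v[0]\|_{\mathcal B^-}$ is small. Then Proposition 3 improves the bound $\sup_\nu S_\nu/e_\nu\le1$ to $\sup_\nu S_\nu/e_\nu\le1/2$. This supremum is at most $1/2$ at $T=0$. It is continuous in $T$, because for a smooth solution the weights are bounded and $S_\nu/e_\nu\to0$ as $\nu\to0,\infty$, locally uniformly in $T$. Therefore, in both time directions and throughout the lifespan,
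$$|u[t]|_\mu+\mu^{-1}|v[t]|_\mu\lesssim b_\mu.\tag{31}$$

Take $v=0$. Summing (31) gives the bound in $\mathcal B$. Also $\sum(1+\mu^2)b_\mu<\infty$, so the derivatives of $u$ up to order two stay bounded. The solution is therefore global.

For general $v$, linearity allows us to normalize $\|v[0]\|_{\mathcal B^-}=\epsilon_0$. Then (31) gives $\|v[t]\|_{\mathcal B^-}\lesssim\|v[0]\|_{\mathcal B^-}$. Integrating this along the segment joining two data proves the Lipschitz bound.

It remains to extend the solution map. By Sobolev embedding, $\|\partial u\|_{L^n}+\|\partial\nabla u\|_{L^{n/2}}\lesssim\|u[t]\|_{\mathcal B}$. So (2) gives
$$\|\partial_t^2v\|_2\lesssim\|v[t]\|_{H^2\times H^1}\lesssim\|v[t]\|_{L^2\times L^2}+\|v[t]\|_{\mathcal B^-}.$$
Gronwall's inequality and integration along a segment yield
$$\|u[t]-u'[t]\|_{L^2\times L^2}\lesssim e^{C|t|}\|u[0]-u'[0]\|_{\mathcal X}.\tag{32}$$

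Let smooth data $f^k$ converge in $\mathcal X$ to $f$, with $\|f\|_{\mathcal B}<\epsilon_0$. Their envelopes converge in $\ell^1$. In the Sobolev case they also converge in $\ell^2(\mu\ge1)$ with weight $\mu^{\sigma-n/2}$. By (31), the high-frequency tails of $u^k[t]$ are small in $\mathcal X$, uniformly in $k$ and $t$. By (32), the remaining frequencies form a Cauchy sequence.

So $u^k$ converges in $C([-T,T];\mathcal X)$, and the limit solves (1). This holds for every approximating sequence, so the extension is well defined and continuous. ∎

### Proof of Theorem 2

Theorem 1 applies to the equation for $u-U$, uniformly for $U$ in a compact set. Let $\zeta$ be a smooth cutoff equal to 1 on $B(0,1)$ and supported in $B(0,2)$. Uniformly in $y$,
$$\big\|\zeta((\cdot-y)/r)\,(f_0-f_0(y),f_1)\big\|_{\mathcal B}\lesssim\sum_\nu\min(1,r\nu)\,|f|_\nu.\tag{33}$$
To prove this, rescale to $r=1$. For the frequencies $\nu\ge1$, multiplication by $\zeta$ is bounded on $\mathcal B$, and $|P_\nu f_0(y)|\lesssim|f|_\nu$. For $\nu<1$, all derivatives of the localized piece are $O(\nu|f|_\nu)$.

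Choose $r$ so small that the left side of (33) is below $\epsilon_0/2$. In the Sobolev case, $r$ depends only on $\|f\|_{\mathcal X}$. Next choose $L$ so large that $\|(1-\zeta(\cdot/L))f\|_{\mathcal B}<\epsilon_0/2$. Cover $\{|x|\le2L+r\}$ by finitely many balls $B(y_i,r/2)$.

Localize data near $f$ using these same cutoffs and the same constants $f_0(y_i)$. Theorem 1 gives finitely many global solutions, each depending continuously on the data in $\mathcal X$. Add back the constants.

For smooth data, finite speed of propagation shows that these solutions agree on the overlaps of the sets $B(y_i,r/2)$ and $\{|x|>2L+r/2\}$, for $|t|\le cr$. Here $c$ depends only on the equation and on $\|f_0\|_\infty$. A finite partition of unity then gives a smooth solution on $[-cr,cr]$, together with the continuous extension of the solution map. ∎

## References

[AIT] A. Ai, M. Ifrim, D. Tataru, *The time-like minimal surface equation in Minkowski space: low regularity solutions*, arXiv:2110.15296.

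[BC] H. Bahouri, J.-Y. Chemin, *Équations d'ondes quasilinéaires et estimations de Strichartz*, Amer. J. Math. 121 (1999).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

[H] L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.

[HKM] T. Hughes, T. Kato, J. Marsden, *Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity*, Arch. Rational Mech. Anal. 63 (1977).

[IPT] M. Ifrim, B. Pineau, D. Tataru, *Rough global solutions for 3D gravity waves with nonlocalized data*, arXiv:2611.36584.

[IT] M. Ifrim, D. Tataru, *Global solutions for cubic quasilinear Schrödinger flows in two and higher dimensions*, preprint, 2024.

[KR] S. Klainerman, I. Rodnianski, *Improved local well-posedness for quasilinear wave equations in dimension three*, Duke Math. J. 117 (2003).

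[L] H. Lindblad, *Counterexamples to local existence for quasilinear wave equations*, Math. Res. Lett. 5 (1998).

[LW] M. Liu, C. Wang, *Concerning ill-posedness for semilinear wave equations*, Calc. Var. PDE 60 (2021).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[RT] I. Rodnianski, T. Tao, *Global regularity for the Maxwell–Klein–Gordon equation with small critical Sobolev norm in high dimensions*, Comm. Math. Phys. 251 (2004).

[ST] H. Smith, D. Tataru, *Sharp local well-posedness results for the nonlinear wave equation*, Ann. of Math. 162 (2005).

[St] J. Sterbenz, *Global regularity for general non-linear wave equations I. (6+1) and higher dimensions*, arXiv:math/0402193.

[Tao] T. Tao, *Global regularity of wave maps I. Small critical Sobolev norm in high dimension*, Int. Math. Res. Not. (2001).

[T1] D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002).

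[T2] D. Tataru, *Nonlinear wave equations*, Proc. ICM 2002, arXiv:math/0304397.

[W] C. Wang, *Sharp local well-posedness for quasilinear wave equations with spherical symmetry*, J. Eur. Math. Soc. 25 (2023), 4459–4520.
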